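\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Po}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Localization for sign-changing Poisson potentials]{Localization for Poisson random Schr\"odinger operators on $\R^d$ with sign-changing analytic impurities}
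\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on $\R^d$, $d\ge2$, with impurities at the points of a Poisson process. The impurity potential is real analytic and decays exponentially. Nothing is assumed about its sign, and all impurities may be identical. We prove Anderson localization and strong dynamical localization in three regimes: at all sufficiently negative energies, in the gaps of a background operator at weak coupling, and away from the one-impurity spectrum at low density. Earlier results for identical Poisson impurities in dimension $d\geq2$ required a potential of one sign. The proof is a multi-scale analysis. Its Wegner estimate comes from Cartan's lemma, applied along a deformation that spreads out the clusters of impurities.
\end{abstract}

\maketitle

\section{Introduction}

A Schr\"odinger operator with impurities at Poisson points is the basic model of an electron in an amorphous medium; see the survey \cite{LMW03}. One expects Anderson localization \cite{And58} at low energies in every dimension. The two standard methods of proof are the multi-scale analysis (MSA) of Fr\"ohlich--Spencer \cite{FS83,DK89} and the fractional moment method of Aizenman--Molchanov \cite{AM93}. Both were designed for potentials that depend monotonically on regularly distributed parameters. In the Poisson model only the positions are random, and moving an impurity is not a monotone perturbation.

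In one dimension, localization for the Poisson model was proved by Stolz \cite{Sto95}, and by Buschmann--Stolz \cite{BS01} without a sign condition. In higher dimensions, the first results needed additional random coupling constants \cite{CH94}. The case of identical impurities was settled by Germinet--Hislop--Klein, for repulsive impurities in \cite{GHK07a} and for attractive ones in \cite{GHK07b}. They built on the work of Bourgain--Kenig \cite{BK05} on Bernoulli potentials. In this approach, adding an impurity moves all eigenvalues in the same direction, unique continuation bounds the shift from below, and Sperner's lemma then gives a Wegner estimate. The first step fails if the impurity potential takes both signs. Non-monotone potentials have been treated for alloy-type models with regular coupling constants \cite{Klo95,Kru12,LPTV15} and for the random displacement model with a reflection symmetric impurity \cite{KLNS12}. To our knowledge, localization for identical Poisson impurities in $d\ge2$ has not been proved for any sign-changing impurity potential.

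We consider, on $L^2(\R^d)$ with $d\ge 2$, the operator
\begin{equation}\label{model}
H=H_0+\lambda\sum_{i}u_i(x-x_i),\qquad H_0=-\Delta+U .
\end{equation}
Here $U$ is any bounded real function, $\lambda\in\R$, and $\{x_i\}$ is a Poisson process of intensity $\varrho>0$. Fix $0<a\le1$. Let $\mathcal U$ be the set of real functions $u$ on $\R^d$ that extend holomorphically to $\{z\in\C^d:|\Im z|<a\}$ and satisfy
\begin{equation}\label{class}
|u(z)|\le e^{-a|\Re z|}\qquad\text{for } |\Im z|<a .
\end{equation}
The shapes $u_i$ are independent of each other and of the positions, and have an arbitrary common law $\nu$ on $\mathcal U$. The main case is that of a point mass $\nu$, in which all impurities are identical.

After multiplication by a constant, which can be absorbed in $\lambda$, the class $\mathcal U$ contains any polynomial times a Gaussian. It also contains the convolution of any bounded compactly supported function with a Gaussian. Thus wells with repulsive cores and dipoles are allowed, as are random mixtures of donors and acceptors.

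Our main result is that, for all $\lambda$ and $\varrho$, the operator \eqref{model} is localized below some energy $E_0$. The same proof covers the gaps of $H_0$ when $\lambda$ is small. It also covers all energies away from the one-impurity spectrum when $\varrho$ is small. Analyticity is essential to the proof, so sign-changing potentials with compact support are not covered.

We replace monotonicity by Cartan's lemma. This way of proving a Wegner estimate inside the induction is due to Bourgain \cite{Bou09}. It goes back to \cite{BGS02} and was developed for non-monotone lattice models by Kr\"uger \cite{Kru12}. Cartan's lemma needs one value of the random parameters at which the operator is known to be non-resonant. Finding such a value is the main difficulty here, because a deformation of the positions cannot remove an impurity or weaken it. We use two observations.

First, resonances in the three regimes are caused by clusters of impurities, and clusters can be dissolved by short moves. In a box of side $L$, with high probability, no cube of side $h\approx(\log L)^{9/10}$ contains much more than its expected number of points. The points of each such cube can then be spread over a fixed lattice. Analytic continuation over the distance $h$ costs a factor $e^{Ch}=L^{o(1)}$ in the exponent, which the induction can afford. This is where $d\geq2$ is used.

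Second, spreading the impurities in a bad region may create new resonances just outside it. We therefore run the induction for all systems that are Poisson in one part of space and frozen on the lattice in the rest. This family is closed under spreading.

The impurities have infinite range, so the resolvent identity couples each box to all of its complement. We iterate it as in the MSA for long-range hopping \cite{Kle93,SWY24}. The elimination of the energy follows the scheme of \cite{BG00,BK05}, and the deduction of dynamical localization follows \cite{GK06}. Unique continuation is never used.

Notation is fixed in \S\ref{not}, and the results are stated in \S\ref{main}. The initial step is treated in \S\ref{init} and the Wegner estimate in \S\ref{weg}. The induction occupies \S\ref{iter} and \S\ref{coup}. Localization is derived in \S\ref{loc}. Three appendices contain auxiliary estimates.

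\section{The notations}\label{not}

\begin{itemize}
\item $|\cdot|$ is the maximum norm on $\R^d$ and $\C^d$. Distances and diameters refer to it. We write $\langle x\rangle=1+|x|$ and $t_+=\max(t,0)$.
\item For $x\in\Z^d$, $\chi_x$ is the indicator of $x+[0,1)^d$. For an operator $A$ on $L^2(\R^d)$ we put $A(x,y)=\|\chi_xA\chi_y\|$.
\item If $s$ is an integer power of $2$, an \emph{$s$-cube} is a set $s(j+[0,1)^d)$ with $j\in\Z^d$. The \emph{block} $Q^*$ of an $s$-cube $Q$ is the union of $Q$ and its $3^d-1$ neighbours.
\item A \emph{configuration} $X$ is a locally finite family of points $x_i$ with shapes $u_i\in\supp\nu$. Here $\mathcal U$ has the topology of locally uniform convergence. The random configuration in \eqref{model} is called $\Pi$.
\item $V_X=\lambda\sum_i u_i(\cdot-x_i)$, $H_X=H_0+V_X$ and $G_X=(H_X-E)^{-1}$. All these operators act on the whole of $L^2(\R^d)$. A bound on a resolvent includes the statement that it exists.
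\item $p(L)=\exp(-\log^{3/2}L)$.
\item $b=(d+2)^2$, $\alpha=4b+16$ and $J=\lceil2\alpha^{3/2}\rceil$.
\end{itemize}

Suppose that $X$ has at most $n$ points in each $1$-cube and no point at distance less than $r$ from $x\in\Z^d$. Then \eqref{class} gives
\begin{equation}\label{tail}
\|\chi_yV_X\|_\infty\le C(d,a)\,|\lambda|\,n\,e^{-\frac a2(r-|x-y|)_+},\qquad y\in\Z^d .
\end{equation}
Almost surely $|V_\Pi(x)|\le C\log(2+|x|)$ with a random constant $C$. Hence $H$ is essentially self-adjoint on $C_c^\infty(\R^d)$ by the Faris--Lavine theorem \cite[Theorem X.38]{RS75}.

\section{Main results}\label{main}

\begin{defn}
An $L$-cube $Q$ is \emph{$(\mu,E)$-good} for the configuration $X$ if
\[
G_{X\cap Q^*}(x,y)\le e^{\sqrt L-\mu|x-y|}\qquad\text{for all }x,y\in\Z^d .
\]
Otherwise it is \emph{$(\mu,E)$-bad}.
\end{defn}

\begin{defn}
Fix an integer power $\ell$ of $2$. A configuration is \emph{spread} if its points are the centres of distinct $\ell$-cubes. An \emph{$L$-ensemble} is a random configuration $(\Pi\cap S)\cup Y$. Here $S$ is a deterministic union of $L$-cubes, and $Y$ is a deterministic spread configuration in $\R^d\setminus S$.
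\end{defn}

In particular, $\Pi$ is an $L$-ensemble, and so is every spread configuration. Let $\Sigma_1$ be the closure of the union of $\sigma(H_0)$ and the sets $\sigma(H_0+\lambda u(\cdot-y))$ with $u\in\supp\nu$ and $y\in\R^d$. We consider the following three regimes.

\begin{itemize}
\item[\textbf{(A)}] \emph{Low energy.} $\lambda$ and $\varrho$ are arbitrary, and $I=(-\infty,E_0]$.
\item[\textbf{(B)}] \emph{Weak coupling.} $\varrho$ is arbitrary, $I$ is a compact interval disjoint from $\sigma(H_0)$, and $|\lambda|\le\lambda_0$.
\item[\textbf{(C)}] \emph{Low density.} $\lambda$ is arbitrary, $I$ is a closed interval, bounded above, with $\dist(I,\Sigma_1)>0$, and $\varrho\le\varrho_0$.
\end{itemize}

In each regime the threshold $E_0\in\R$, $\lambda_0>0$ or $\varrho_0>0$ depends on the remaining data. The estimate for Green's functions is as follows.

\begin{thm}\label{green}
In each of the regimes {\rm(A)}, {\rm(B)}, {\rm(C)} one can choose the threshold, a number $m>0$, and powers $\ell$ and $L_0$ of $2$ with the following property. Let $L_{k+1}=L_k^\alpha$. Then for every $k\ge0$, every $E\in I$, every $L_k$-ensemble $X$ and every $L_k$-cube $Q$,
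\[
\Po\{Q\text{ is $(m,E)$-bad for }X\}\le p(L_k).
\]
\end{thm}

From it we derive the main theorem.

\begin{thm}\label{thmloc}
Let $d\ge2$ and let $H$ be given by \eqref{model}. In each of the regimes {\rm(A)}, {\rm(B)}, {\rm(C)}, with the threshold and the number $m$ from Theorem \ref{green}, the following hold.
\begin{enumerate}
\item[(i)] Almost surely the spectrum of $H$ in $I$ is pure point. Every eigenfunction $\psi$ with eigenvalue in $I$ satisfies $\|\chi_x\psi\|\le C_\psi e^{-m|x|/12}$.
\item[(ii)] For every compact interval $I'\subset I$ there are $C,c>0$ such that, for all $x,y\in\Z^d$,
\[
\Ex\,\sup_{t\in\R}\|\chi_xe^{-itH}\one_{I'}(H)\chi_y\|\le C\exp\big(-c\log^{3/2}\langle x-y\rangle\big).
\]
\end{enumerate}
\end{thm}

\begin{rem}
Suppose that $\lambda u$ takes a negative value for some $u\in\supp\nu$. Then clusters of many impurities form arbitrarily deep wells. So the spectrum is almost surely unbounded below, and regime (A) is not vacuous. For $U=0$ the spectrum is in fact all of $\R$, apart from some exceptional cases \cite{AIKN06}.
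\end{rem}

\begin{rem}
Let $U=0$ and let all impurities have the same shape $u$. Then $\Sigma_1$ consists of $[0,\infty)$ and the finitely many negative eigenvalues of $-\Delta+\lambda u$. For each $\delta>0$ and small $\varrho$, regime (C) gives localization on all of $(-\infty,-\delta]$ outside the $\delta$-neighbourhoods of these eigenvalues.
\end{rem}

\section{The initial step}\label{init}

We begin with a lemma that assembles a resolvent from local approximations. Fix $C_0=C_0(d)$ such that $\sum_{y\in\Z^d}e^{-\delta|y|/2}\le C_0\delta^{-d}$ for $0<\delta\le1$.

\begin{lem}\label{patch}
Let $0<\delta<\mu\le a/2$, $A\ge1$ and $r>0$ satisfy
\begin{equation}\label{patchcond}
C_0A^2\delta^{-d}e^{-\delta r/2}\le\tfrac12 .
\end{equation}
Let $V$ be a bounded real potential. Suppose that for each $x\in\Z^d$ there is a bounded real potential $V_x$ such that $G_x=(H_0+V_x-E)^{-1}$ exists and, for all $y\in\Z^d$,
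\[
G_x(x,y)\le Ae^{-\mu|x-y|},\qquad\|\chi_y(V-V_x)\|_\infty\le Ae^{-\frac a2(r-|x-y|)_+}.
\]
Then $G=(H_0+V-E)^{-1}$ satisfies $G(x,y)\le2Ae^{-(\mu-\delta)|x-y|}$ for all $x,y\in\Z^d$.
\end{lem}

\begin{proof}
Let $\psi\in H^2(\R^d)$ and $\varphi=(H_0+V-E)\psi$. Then $\psi=G_x\varphi-G_x(V-V_x)\psi$ for each $x$. Since $\mu\le a/2$, this gives
\begin{equation}\label{subh}
\|\chi_x\psi\|\le\sum_yAe^{-\mu|x-y|}\|\chi_y\varphi\|+\sum_yT(x-y)\|\chi_y\psi\|,
\end{equation}
where $T(y)=A^2e^{-\mu\max(|y|,r)}$. By \eqref{patchcond},
\[
\sum_yT(y)e^{(\mu-\delta)|y|}\le A^2\sum_ye^{-\delta\max(|y|,r)}\le\tfrac12 .
\]
Young's inequality and \eqref{subh} give $\|\psi\|\le C\|\varphi\|$. The operator is self-adjoint, so $G$ exists. Now take $\varphi=\chi_{y_0}\varphi$ with $\|\varphi\|=1$ and iterate \eqref{subh}. The $n$-th term, $n\ge0$, is at most $2^{-n}Ae^{-(\mu-\delta)|x-y_0|}$. Summing over $n$ proves the claim.
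\end{proof}

We also use two forms of the Combes--Thomas estimate \cite{CT73,GK03}. Let $W$ be a bounded real potential and $G=(-\Delta+W-E)^{-1}$.
\begin{itemize}
\item[(CT1)] If $W\ge E+1$, then $G(x,y)\le De^{-|x-y|/2}$ with $D=D(d)$.
\item[(CT2)] If $\|W\|_\infty\le w$, $E\le E_+$ and $\dist(E,\sigma(-\Delta+W))\ge c>0$, then $G(x,y)\le De^{-4m|x-y|}$. Here $D$ and $m\in(0,a/8]$ depend only on $d,a,w,E_+,c$.
\end{itemize}

\begin{thm}\label{initial}
In each regime one can choose $m\in(0,a/4]$, $\ell$, $\lambda_1$ and $E_+$ with the following property. For every sufficiently large power $L_0$ of $2$ there is a choice of the threshold for which
\begin{equation}\label{standing}
|\lambda|\le\lambda_1,\qquad I\subset(-\infty,E_+],\qquad\varrho\,\ell^d\le\tfrac18,
\end{equation}
and for which every $L_0$-cube is $(2m,E)$-good with probability at least $1-p(L_0)$, for every $E\in I$ and every $L_0$-ensemble.
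\end{thm}

\begin{proof}
In regimes (A) and (B), choose $\ell$ with $\varrho\ell^d\le1/8$. Given $L_0$, choose $n\ge1$ so large that any $L_0$-ensemble has at most $n$ points in a given block with probability at least $1-p(L_0)$. On this event, the potential created by the block is bounded by $|\lambda|n$.

In regime (A), take $m=a/4$, $\lambda_1=|\lambda|$, $E_+=0$ and $E_0=-\|U\|_\infty-|\lambda|n-1$. Then (CT1) gives the claim as soon as $e^{\sqrt{L_0}}\ge D$.

In regime (B), let $c=\dist(I,\sigma(H_0))$, $\lambda_1=1$ and $E_+=\max I$. Take $D$ and $m$ from (CT2), with $w=\|U\|_\infty+1$ and with $c/2$ in place of $c$. Then $\lambda_0=\min(1,c/2)/n$ works as soon as $e^{\sqrt{L_0}}\geq D$.

In regime (C), let $\lambda_1=|\lambda|$ and $E_+=\max I$. Take $D$ and $m$ from (CT2), with $w=\|U\|_\infty+|\lambda|$ and $c=\dist(I,\Sigma_1)$. Let $Y$ be a finite spread configuration with $\ell\ge1$. For $x\in\Z^d$ let $V_x$ be the potential of a point of $Y$ nearest to $x$, or $V_x=0$ if $Y$ is empty. All other points of $Y$ are at distance at least $\ell/2$ from $x$.

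By \eqref{tail}, the hypotheses of Lemma \ref{patch} hold with $\mu=4m$, $\delta=m$, $r=\ell/2$ and a constant $A$ independent of $\ell$, provided $\ell$ is large. Fix such an $\ell$. Then $G_Y(x,y)\le2Ae^{-3m|x-y|}$. Finally let $e^{\sqrt{L_0}}\ge2A$ and
\[
\varrho_0=\min\big(\ell^{-d}/8,\ (3L_0)^{-d}p(L_0)\big).
\]
With probability at least $1-p(L_0)$, a given block contains no Poisson point. On this event the configuration in the block is spread, and the cube is good.
\end{proof}

\section{The Wegner estimate}\label{weg}

In \S\ref{weg}--\S\ref{coup} we assume \eqref{standing} and fix $E\le E_+$. We write $l$ for a large power of $2$ and put $L=l^\alpha$. ``Large'' and all constants depend only on $d,a,\|U\|_\infty,m,\ell,\lambda_1,E_+$. Let $h$ be the power of $2$ with
\[
\tfrac12(\log L)^{9/10}<h\le(\log L)^{9/10}.
\]
For large $l$ we have $\max(1,\ell)\le h\le l$.

The following theorem says that if one placement of the impurities is non-resonant, then most placements in the same $h$-cubes are non-resonant.

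\begin{thm}\label{wegner}
Let $l$ be large and let $\Gamma$ be a union of at most $\sqrt l$ many $l$-cubes. Let $H^0=-\Delta+V^0$, where $V^0$ is real and
\[
\|V^0\|_\infty\le l,\qquad\|(H^0-E)^{-1}\|\le e^{2\sqrt l}.
\]
Let $q_1,\dots,q_K\subset\Gamma$ be $h$-cubes, not necessarily distinct, with $K\le l^{d+1}$. Let $u_i\in\mathcal U$ and let $z_i^0$ be an interior point of $q_i$. Let $z_1,\dots,z_K$ be independent, with $z_i$ uniform in $q_i$, and put
\[
W=\lambda\sum_{i=1}^K\big(u_i(\cdot-z_i)-u_i(\cdot-z_i^0)\big).
\]
Then $\|(H^0+W-E)^{-1}\|\le e^{L^{1/4}}$ with probability at least $1-e^{-l}$.
\end{thm}

The proof uses two lemmas, which are proved in Appendices \ref{appA} and \ref{appB}.

\begin{lem}\label{cartan}
Let $0<w\le1$ and $M\ge1$. Let $f$ be holomorphic on $\{-1<\Re s<2,\ |\Im s|<w\}$, with $|f|\le e^M$ and $f(0)=1$. Then, with an absolute constant $C$,
\[
{\rm meas}\{s\in[0,1]:|f(s)|<e^{-T}\}\le C\exp\big(-e^{-C/w}\,T/M\big)\qquad\text{for all }T>0 .
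\]
\end{lem}

\begin{lem}\label{finiterank}
In the setting of Theorem \ref{wegner}, let $G^0=(H^0-E)^{-1}$ and let $\Gamma'$ be the $l$-neighbourhood of $\Gamma$. There is an operator $F=F\one_{\Gamma'}$ with
\[
\rank F\le l^b,\qquad\|G^0\one_{\Gamma'}-F\|\le l^{-d-3}.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{wegner}]
We may assume $K\ge1$. The vector $z=(z_i)$ is uniform in the convex set $\mathcal Q=\prod_iq_i\subset\R^{dK}$. Write $z=z^0+s(\zeta-z^0)$ with $\zeta\in\partial\mathcal Q$ and $s\in[0,1]$. Then $s$ is independent of $\zeta$ and has density $dKs^{dK-1}\le dK$. We fix $\zeta$ and write $W=W(s)$.

We have $|\zeta_i-z_i^0|\le h$. So by \eqref{class}, $W(s)$ extends holomorphically, in operator norm, to the rectangle $-1<\Re s<2$, $|\Im s|<a/h$. On this rectangle the real part of each point moves by at most $2h$. Hence
\[
\|W(s)\|_\infty\le l^{d+2},\qquad\|\one_{\R^d\setminus\Gamma'}W(s)\|_\infty\le e^{-al/2}.
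\]
By Lemma \ref{finiterank}, the operator $R(s)=G^0W(s)-FW(s)$ satisfies
\[
\|R(s)\|\le l^{-1}+e^{2\sqrt l-al/2}\le\tfrac12 .
\]
Put $\Phi(s)=(1+R(s))^{-1}FW(s)$. Then $\rank\Phi(s)\le l^b$ and $1+\|\Phi(s)\|\le e^l$. Moreover,
\[
H^0+W(s)-E=(H^0-E)(1+R(s))(1+\Phi(s)).
\]

The function $f(s)=\det(1+\Phi(s))$ is holomorphic on the rectangle. It satisfies $f(0)=1$ and $|f|\le e^M$, where $M=l^{b+1}$. At most $2l^b$ singular values of $1+\Phi(s)$ differ from $1$. Each of them is at most $e^l$, and their product is $|f(s)|$. Therefore $\|(1+\Phi(s))^{-1}\|\le e^{2M}/|f(s)|$, and
\begin{equation}\label{normdet}
\|(H^0+W(s)-E)^{-1}\|\le e^{3M}/|f(s)| .
\end{equation}

Apply Lemma \ref{cartan} with $w=a/h$ and $T=\frac12L^{1/4}=\frac12l^{b+4}$. Since $h\le(\alpha\log l)^{9/10}$, we have $e^{C/w}\le l$ for large $l$. Thus $|f(s)|\ge e^{-T}$ for all $s\in[0,1]$ outside a set of measure at most $Ce^{-l^2/2}$. For such $s$, the right side of \eqref{normdet} is at most $e^{L^{1/4}}$. Since $dK\cdot Ce^{-l^2/2}\le e^{-l}$, the theorem follows by integrating over $\zeta$.
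\end{proof}

\section{Iteration theorem}\label{iter}

The induction parameters are
\[
L_{k+1}=L_k^\alpha,\qquad m_0=2m,\qquad m_{k+1}=m_k-\frac2{\log L_k}.
\]
If $L_0$ is large, then $m\le m_k\le a/2$ for all $k$. For the fixed energy $E$, consider the following statement.
\begin{itemize}
\item[$({\bf P})_k$:] For every $L_k$-ensemble, every $L_k$-cube is $(m_k,E)$-bad with probability at most $p(L_k)$.
\end{itemize}

\begin{thm}\label{iteration}
Let $0<m\le a/4$ and assume \eqref{standing}. There is a number $\underline L$, depending only on $d,a,\|U\|_\infty,m,\ell,\lambda_1,E_+$, such that if $L_0\ge\underline L$, then $({\bf P})_k$ implies $({\bf P})_{k+1}$ for every $k\ge0$.
\end{thm}

This section contains the probabilistic part of the proof, which is completed in \S\ref{coup}. Assume $({\bf P})_k$ and put $l=L_k$ and $L=L_{k+1}$. For $l$-cubes, ``good'' means $(m_k,E)$-good.

Fix an $L$-ensemble $X=(\Pi\cap S)\cup Y$ and an $L$-cube. Only the block of this cube matters, so we may assume that $S$ and $Y$ lie in that block. We must show that
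\begin{equation}\label{goal}
G_X(x,y)\le e^{\sqrt L-m_{k+1}|x-y|}\qquad\text{for all }x,y\in\Z^d
\end{equation}
with probability at least $1-p(L)$.

Note that $X$ is also an $l$-ensemble. Call an $l$-cube \emph{active} if its block meets $S$. There are at most $L^d$ active cubes. Every other $l$-cube is good, because for it the event in $({\bf P})_k$ is deterministic and $p(l)<1$.

\subsection{Spreading}
We realize $\Pi$ independently in the $h$-cubes. In each $h$-cube we take a Poisson number of independent labelled points, each with a uniform position and a shape of law $\nu$. Call an $h$-cube \emph{crowded} if it contains more than $(h/\ell)^d$ points of $\Pi$.

The mean number of points in an $h$-cube is at most $\frac18(h/\ell)^d$. So an $h$-cube is crowded with probability at most $(e/8)^{(h/\ell)^d}\le e^{-(h/\ell)^d}$. Since $d\ge2$, we have $h^d\ge2^{-d}\log^{9/5}L$. Hence the event $\mathcal C$ that $S$ contains no crowded cube satisfies
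\begin{equation}\label{crowd}
\Po(\mathcal C^c)\le(3L)^de^{-(h/\ell)^d}\le\tfrac14p(L).
\end{equation}

Let $B\subset S$ be a union of $l$-cubes that contains no crowded cube. Enumerate the $\ell$-cubes inside each $h$-cube once and for all. In each $h$-cube of $B$, move the $i$-th point of $\Pi$ to the centre of the $i$-th $\ell$-cube, keeping its shape. Call the resulting configuration $X^B$. It is determined by $X\setminus B$ and by the numbers and shapes of the points in the $h$-cubes of $B$. Conditionally on $\Pi\cap B$, it is an $l$-ensemble with random region $S\setminus B$.

\subsection{Choice of the region}
Let $\mathcal A$ be a family of fewer than $J$ active cubes. For $j\ge1$, let $N_j=N_j(\mathcal A)$ be the union of the cubes of side $(6j+1)l$ concentric with the members of $\mathcal A$. Put $B_j=B_j(\mathcal A)=S\cap N_j$.

\begin{lem}\label{region}
With probability at least $1-\frac34p(L)$, the event $\mathcal C$ occurs and there are $\mathcal A$ and $j\le J$ such that all $l$-cubes are good for $X^{B_j(\mathcal A)}$.
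\end{lem}

\begin{proof}
Cubes with disjoint blocks are bad independently. So the probability that $X$ has $J$ bad cubes with pairwise disjoint blocks is at most $(L^dp(l))^J$.

Next fix $\mathcal A$. Let $\mathcal F_j$ be the event that $B_j$ contains no crowded cube and that some $l$-cube whose block meets $N_j$ is bad for $X^{B_j}$. The number of $l$-cubes whose block meets $N_j$ is bounded by a constant $C$, and their blocks lie in $N_{j+1}$. So $\mathcal F_j$ is determined by $\Pi\cap N_{j+1}$. Conditionally on $\Pi\cap N_j$, the configuration $X^{B_j}$ is an $l$-ensemble whenever it is defined. By $({\bf P})_k$,
\[
\Po(\mathcal F_j\mid\Pi\cap N_j)\le Cp(l).
\]
The events $\mathcal F_1,\dots,\mathcal F_{j-1}$ are determined by $\Pi\cap N_j$. Therefore
\[
\Po(\mathcal F_1\cap\dots\cap\mathcal F_J)\le(Cp(l))^J .
\]
There are at most $L^{dJ}$ families $\mathcal A$. Since $J\ge2\alpha^{3/2}$, for large $l$ we have
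\[
(L^dp(l))^J+L^{dJ}(Cp(l))^J\le\tfrac12p(L).
\]

Suppose that $\mathcal C$ occurs and that none of the exceptional events above occurs. Let $\mathcal A$ be a maximal family of cubes that are bad for $X$ and have pairwise disjoint blocks. It has fewer than $J$ members. By maximality, the block of every cube that is bad for $X$ lies in $N_1$.

Choose $j\le J$ such that $\mathcal F_j$ fails. Then all cubes whose block meets $N_j$ are good for $X^{B_j}$. Every other cube is good for $X$, and $X$ agrees with $X^{B_j}$ on its block. Together with \eqref{crowd}, this proves the lemma.
\end{proof}

\subsection{Separated groups}
For each pair $(\mathcal A,j)$ with $j\le J$ we fix a number $R\in[L^{1/3},L^{2/5}]$ and a partition of the cubes forming $N_j$ into groups, such that
\begin{equation}\label{groups}
\text{each group has diameter}\le R,\quad\text{distinct groups have distance}\ge R\log^2L .
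\end{equation}
To construct them, start with single cubes and $R=L^{1/3}$. As long as two groups are at distance less than $R\log^2L$, merge them and replace $R$ by $3R\log^2L$. This stops after fewer than $J$ steps.

Write $B=B_j(\mathcal A)$. Let $\Gamma_g$ be the nonempty intersections of $B$ with the groups, and put
\[
W_g=V_{X\cap\Gamma_g}-V_{X^B\cap\Gamma_g}.
\]
Then $H_X=H_{X^B}+\sum_gW_g$.

\begin{lem}\label{nonres}
With probability at least $1-\frac14p(L)$, the following holds for all $\mathcal A$, all $j\le J$ and all $g$. If $\mathcal C$ occurs and $\|G_{X^B}\|\le e^{2\sqrt l}$, then
\begin{equation}\label{NR}
\|(H_{X^B}+W_g-E)^{-1}\|\le e^{L^{1/4}} .
\end{equation}
\end{lem}

\begin{proof}
Fix $\mathcal A$, $j$ and $g$. Condition on $X\setminus B$ and on the numbers and shapes of the points in the $h$-cubes of $B$. These data determine whether $\mathcal C$ occurs, and they determine $X^B$. Given these data, the points in $\Gamma_g$ are independent and uniform in their $h$-cubes.

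On $\mathcal C$, each $1$-cube contains at most $(h/\ell)^d$ points of $X^B$. So $\|U+V_{X^B}\|_\infty\le l$ by \eqref{tail}. The set $\Gamma_g$ consists of a bounded number of $l$-cubes and contains at most $l^{d+1}$ points. Theorem \ref{wegner}, with $H^0=H_{X^B}$, shows that \eqref{NR} fails with conditional probability at most $e^{-l}$. Finally, $J^2L^{dJ}e^{-l}\le\frac14p(L)$.
\end{proof}

\section{Coupling lemma and the proof of Theorem \ref{green}}\label{coup}

\subsection{Coupling lemma}
The remaining part of the induction step is deterministic.

\begin{lem}\label{coupling}
Suppose that $\mathcal C$ occurs and that all $l$-cubes are good for $X^B$, where $B=B_j(\mathcal A)$ and $j\le J$. Then $\|G_{X^B}\|\le e^{2\sqrt l}$. If in addition \eqref{NR} holds for every $g$, then \eqref{goal} holds.
\end{lem}

\begin{proof}
Put $\delta=1/\log l$ and $\mu=m_k-\delta$.

\smallskip
\textbf{Step 1: the spread system.} For $x\in\Z^d$, let $Q$ be the $l$-cube containing $x$, and let $V_x=V_{X^B\cap Q^*}$. All points outside $Q^*$ are at distance at least $l$ from $x$. By goodness and \eqref{tail}, Lemma \ref{patch} applies with rate $m_k$, $A=e^{\sqrt l}$ and $r=l$. So $G^0=G_{X^B}$ satisfies
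\begin{equation}\label{G0}
G^0(x,y)\le2e^{\sqrt l}e^{-\mu|x-y|}.
\end{equation}
In particular $\|G^0\|\le e^{2\sqrt l}$. If $B$ is empty, then \eqref{G0} already gives \eqref{goal}.

\smallskip
\textbf{Step 2: one group restored.} Let $G^g=(H_{X^B}+W_g-E)^{-1}$. The resolvent identity gives
\begin{equation}\label{expand}
G^g=G^0-G^0W_gG^0+G^0W_gG^gW_gG^0 .
\end{equation}
Since $\Gamma_g$ contains at most $l^{d+1}$ points, we have
\begin{equation}\label{Wg}
\|\chi_zW_g\|_\infty\le l^{d+2}e^{-a\dist(z,\Gamma_g)},\qquad z\in\Z^d .
\end{equation}
As $\mu\le a/2$, the bounds \eqref{G0} and \eqref{Wg} imply
\[
(G^0W_gG^0)(x,y)\le e^{l}e^{-\mu|x-y|},\qquad\|\chi_xG^0W_g\|\le e^{l}e^{-\mu\dist(x,\Gamma_g)}.
\]
By \eqref{NR}, the last term of \eqref{expand} contributes at most
\[
\exp\big(2l+L^{1/4}-\mu\dist(x,\Gamma_g)-\mu\dist(y,\Gamma_g)\big)
\]
to $G^g(x,y)$. By \eqref{groups}, $|x-y|\le\dist(x,\Gamma_g)+\dist(y,\Gamma_g)+R$. Since $R\ge L^{1/3}$ and $\mu\le1/2$, we conclude that
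\begin{equation}\label{Gg}
G^g(x,y)\le e^{2R}e^{-\mu|x-y|}.
\end{equation}

\smallskip
\textbf{Step 3: all groups restored.} For $x\in\Z^d$, choose $g$ such that $\Gamma_g$ is nearest to $x$, and put $V_x=V_{X^B}+W_g$. By \eqref{groups}, every other $\Gamma_{g'}$ is at distance at least $r=\frac12R\log^2L$ from $x$. Also $V_X-V_x=\sum_{g'\ne g}W_{g'}$.

By \eqref{Wg} and \eqref{Gg}, the hypotheses of Lemma \ref{patch} hold with rate $\mu$ and $A=e^{2R}$. Condition \eqref{patchcond} is satisfied because $\delta r/2\ge\frac14R\log L$. Hence
\[
G_X(x,y)\le2e^{2R}e^{-(m_k-2\delta)|x-y|}.
\]
Since $R\le L^{2/5}$ and $m_k-2\delta=m_{k+1}$, this gives \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{iteration}}
The events of Lemmas \ref{region} and \ref{nonres} both occur with probability at least $1-p(L)$. On their intersection, take $B$ from Lemma \ref{region}. The first assertion of Lemma \ref{coupling} and Lemma \ref{nonres} give \eqref{NR} for every $g$. The second assertion of Lemma \ref{coupling} then gives \eqref{goal}. \qed

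\subsection{Proof of Theorem \ref{green}}
Choose $m,\ell,\lambda_1,E_+$ as in Theorem \ref{initial}. They determine $\underline L$ in Theorem \ref{iteration}. Choose $L_0\ge\underline L$ large enough for Theorem \ref{initial}, and then choose the threshold. For each $E\in I$ the statement $({\bf P})_0$ holds, and hence $({\bf P})_k$ holds for all $k$. Since $m_k\ge m$, the theorem follows. \qed

\section{Proof of Theorem \ref{thmloc}}\label{loc}

Fix a compact interval $I'\subset I$. From now on constants may depend on all the data, including $I'$. Theorem \ref{green}, applied to the empty configuration, shows that $I$ is at positive distance from $\sigma(H_0)$. We need two standard facts, which are proved in Appendix \ref{appC}.

\begin{lem}\label{standard}
\begin{enumerate}
\item[(i)] There is a neighbourhood of $I'$ in which, for every finite configuration $X$, the spectrum of $H_X$ consists of at most $C(\#X)^d$ eigenvalues.
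\item[(ii)] $\Ex\,\|\langle x\rangle^{-d}\one_{I'}(H)\|_{\rm HS}^2<\infty$.
\end{enumerate}
\end{lem}

A \emph{normalized solution} with energy $E$ is a function $\psi\in H^2_{\rm loc}(\R^d)$ with $H\psi=E\psi$ and $\|\langle x\rangle^{-d}\psi\|=1$. It satisfies $\|\chi_x\psi\|\le C\langle x\rangle^d$. We use the generalized eigenfunction expansion \cite{PSW89} in the following form. If $\langle x\rangle^{-d}\one_{I'}(H)$ is Hilbert--Schmidt, then a normalized solution exists for almost every $E\in I'$ with respect to the spectral measure of $H$.

Let $k$ be large, and write $l=L_k$, $L=L_{k+1}$ and $\Lambda(r)=[-r,r)^d$. In this section goodness refers to the configuration $\Pi$. Fix an $e^{-l}$-net of $I'$ with at most $Ce^l$ points. Let $\Omega_k$ be the event that the following three conditions hold.
\begin{itemize}
\item[(a)] For each $y\in\Z^d$, the cube $y+[0,1)^d$ contains at most $l+|y|$ points of $\Pi$.
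\item[(b)] For each $E'$ in the net, at most $l^2$ of the $l$-cubes in $\Lambda(l^4)$ are $(m,E')$-bad.
\item[(c)] Let $r\in l\N$ with $r\le l^4$. Let $\xi\in\sigma(H_{\Pi\cap\Lambda(r)})$ satisfy $\dist(\xi,I')\le e^{-l}$, and let $E'$ be the point of $I'$ nearest to $\xi$. Then all $l$-cubes in $\Lambda(8L^4)\setminus\Lambda(2l^4)$ are $(m,E')$-good.
\end{itemize}

\begin{lem}\label{Omega}
For large $k$ we have $\Po(\Omega_k^c)\le p(l)^{1/2}$.
\end{lem}

\begin{proof}
Condition (a) fails with probability at most $e^{-l}$.

If (b) fails at $E'$, then $\Lambda(l^4)$ contains at least $3^{-d}l^2$ bad cubes with pairwise disjoint blocks. By independence and Theorem \ref{green}, (b) fails with probability at most
\[
Ce^l\big(2^dl^{3d}p(l)\big)^{3^{-d}l^2}\le e^{-l}.
\]

The energies in (c) are determined by $\Pi\cap\Lambda(l^4)$. By Lemma \ref{standard}(i), their expected number is at most $l^C$. The blocks of the cubes in (c) do not meet $\Lambda(l^4)$. Conditioning on $\Pi\cap\Lambda(l^4)$ and using Theorem \ref{green}, we see that (c) fails with probability at most $l^Cp(l)$.
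\end{proof}

\begin{lem}\label{decay}
Let $k$ be large and let $\Omega_k$ occur. Let $\psi$ be a normalized solution with energy $E\in I'$ such that $\|\one_{\Lambda(l)}\psi\|\ge e^{-l}$. Then
\[
\|\chi_x\psi\|\le e^{-m|x|/12}\qquad\text{for }4l^4\le|x|\le4L^4 .
\]
\end{lem}

\begin{proof}
Call an $l$-cube \emph{regular} if it is $(m,E')$-good for some $E'$ with $|E-E'|\le e^{-l}$.

\smallskip
\textbf{Step 1: decay in regular regions.} Let $x\in\Z^d$ lie in a regular cube $Q$, with $|x|\le L^5$. Then
\[
(H_{\Pi\cap Q^*}-E')\psi=(E-E'-V_{\Pi\setminus Q^*})\psi .
\]
The function $\psi$ grows at most polynomially. By (a) and interior elliptic estimates, so does $\nabla\psi$. The resolvent decays exponentially, so we may apply it to this identity, by inserting a cutoff and removing it. Goodness, (a) and \eqref{class} then give
\[
\|\chi_x\psi\|\le\sum_yT(x-y)\|\chi_y\psi\|,\qquad T(y)=e^{2\sqrt l}\langle y\rangle e^{-m\max(|y|,l)} .
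\]
Note that $\sum_yT(y)e^{m|y|/2}\le\frac12$.

Now let $l\le R\le8L^4$ and $|x|\le8L^4$. Suppose that all $y\in\Z^d$ with $|y-x|\le R$ lie in regular cubes. We claim that
\begin{equation}\label{regdecay}
\|\chi_x\psi\|\le e^{-mR/3}.
\end{equation}
The function $y\mapsto e^{-m|x-y|/2}\|\chi_y\psi\|$ attains its maximum $\mathcal M>0$ at some point $y_0$. If $|y_0-x|\le R$, the previous inequality at $y_0$ gives $\mathcal M\le\mathcal M/2$, which is impossible. So $|y_0-x|>R$, and
\[
\|\chi_x\psi\|\le\mathcal M\le C\sup_{s\ge R}(1+|x|+s)^de^{-ms/2}\le e^{-mR/3}.
\]

\smallskip
\textbf{Step 2: locating the energy.} Consider the $l^3$ layers $\Lambda((j+1)l)\setminus\Lambda(jl)$ with $0\le j<l^3$. By (b), at most $l^2$ of them contain a cube that is not regular. So some $l/2$ consecutive layers consist of regular cubes. Choose $r\in l\N$ nearest to the middle of these layers. By \eqref{regdecay},
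\begin{equation}\label{shell}
\|\chi_x\psi\|\le e^{-ml^2/30}\qquad\text{whenever }\big||x|-r\big|\le l^2/10 .
\end{equation}

Let $\eta$ be a smooth cutoff, with derivatives bounded independently of $r$, that equals $1$ on $\Lambda(r)$ and vanishes outside $\Lambda(r+1)$. Then
\[
(H_{\Pi\cap\Lambda(r)}-E)(\eta\psi)=[-\Delta,\eta]\psi-V_{\Pi\setminus\Lambda(r)}\,\eta\psi .
\]
The commutator term has norm at most $e^{-cl^2}$, by \eqref{shell}, (a) and interior elliptic estimates. So does the last term. Indeed, $V_{\Pi\setminus\Lambda(r)}$ is at most $e^{-cl^2}$ on $\Lambda(r-l^2/20)$, and \eqref{shell} applies on the rest of the support of $\eta$.

Since $\|\eta\psi\|\ge e^{-l}$, there is $\xi\in\sigma(H_{\Pi\cap\Lambda(r)})$ with $|E-\xi|\le e^{-l}$.

\smallskip
\textbf{Step 3: conclusion.} The point $E'$ of $I'$ nearest to $\xi$ satisfies $|E-E'|\le e^{-l}$. By (c), all $l$-cubes in $\Lambda(8L^4)\setminus\Lambda(2l^4)$ are regular. The lemma follows from \eqref{regdecay} with $R=|x|/4$.
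\end{proof}

\begin{proof}[Proof of Theorem \ref{thmloc}]
By Lemma \ref{Omega} and the Borel--Cantelli lemma, almost surely $\Omega_k$ occurs for all large $k$. Every normalized solution $\psi$ satisfies $\|\one_{\Lambda(L_k)}\psi\|\ge e^{-L_k}$ for all large $k$. The annuli in Lemma \ref{decay} cover all large $x$. So every normalized solution with energy in $I'$ satisfies $\|\chi_x\psi\|\le e^{-m|x|/12}$ for all large $x$. It is therefore an eigenfunction of $H$.

By Lemma \ref{standard}(ii) and the eigenfunction expansion, the spectral measure in $I'$ is carried by the eigenvalues. Every eigenfunction is a multiple of a normalized solution. Exhausting $I$ by compact intervals proves (i).

For (ii), let $(\psi_n)$ be an orthonormal basis of $\Ran\one_{I'}(H)$ consisting of eigenfunctions. Put $w_n=\|\langle x\rangle^{-d}\psi_n\|^2$. Then $\Ex\sum_nw_n<\infty$ by Lemma \ref{standard}(ii). Given a large $x\in\Z^d$, choose $k$ with $4l^4\le|x|\le4L^4$.

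On $\Omega_k$, apply Lemma \ref{decay} to $w_n^{-1/2}\psi_n$. Either its norm on $\Lambda(l)$ is less than $e^{-l}$, or its norm on $x+[0,1)^d$ is at most $e^{-m|x|/12}\le e^{-l}$. In both cases
\[
\|\chi_0\psi_n\|\,\|\chi_x\psi_n\|\le C\langle x\rangle^de^{-l}w_n .
\]
We sum over $n$ on $\Omega_k$, and use the trivial bound $1$ on its complement. This gives
\[
\Ex\,\sup_t\|\chi_xe^{-itH}\one_{I'}(H)\chi_0\|\le C\langle x\rangle^de^{-l}+p(l)^{1/2}.
\]
Since $l\ge(|x|/4)^{1/(4\alpha)}$, this is (ii) for $y=0$. All constants are unchanged when $U$ is translated, so (ii) holds for every $y$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{cartan}}\label{appA}

We use Cartan's lower bound \cite[Lecture 11, Theorem 4]{Lev96} in the following form. Let $f$ be holomorphic near the closed disc of radius $6R$ about a real point $s_0$. Suppose that $|f|\le e^{M'}$ on this disc and that $|f(s_0)|\ge e^{-M'}$. Then for $0<\eta\le1/8$,
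\begin{equation}\label{levin}
|f|\ge\exp\big(-C_1M'\log(1/\eta)\big)\quad\text{on }[s_0-R,s_0+R]
\end{equation}
outside a set of measure at most $2\eta R$. Here $C_1\ge1$ is an absolute constant.

Take $R=w/7$, $s_0=0$ and $M_0=M$. Suppose that $s_j\in[0,1]$ satisfies $|f(s_j)|\ge e^{-M_j}$, where $M_j\ge M$, and that $s_j+R<1$. By \eqref{levin} with $\eta=1/8$, there is $s_{j+1}\in[s_j+R/2,s_j+R]$ with
\[
|f(s_{j+1})|\ge e^{-M_{j+1}},\qquad M_{j+1}=3C_1M_j .
\]
This produces at most $2/R+1$ points, and the intervals $[s_j,s_j+R]$ cover $[0,1]$. All the $M_j$ are at most $M^*=e^{C_2/w}M$, where $C_2$ is absolute.

Now put $\eta=\exp(-T/(C_1M^*))$. If $\eta\le1/8$, apply \eqref{levin} at each $s_j$ with $M'=M^*$. It shows that $|f|\ge e^{-T}$ on $[0,1]$ outside a set of measure at most $(2/R+1)\cdot2\eta R\le6\eta$. If $\eta>1/8$, the measure in question is trivially at most $8\eta$. \qed

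\section{Proof of Lemma \ref{finiterank}}\label{appB}

Put $\tau=l^{-d-4}$. Then
\[
G^0=\int_0^\tau e^{-t(H^0-E)}\,dt+e^{\tau E}G^0e^{-\tau H^0}.
\]
Since $H^0\ge-l$ and $E\le E_+$, the integral has norm at most $2\tau$, and $e^{\tau E}\le2$.

Let $\Gamma''$ be the open $2l$-neighbourhood of $\Gamma$. Its volume is at most $l^{d+1}$. Let $H''$ be the Dirichlet restriction of $H^0$ to $\Gamma''$, and extend functions of $H''$ by zero outside $L^2(\Gamma'')$. Let $\beta$ be the probability that the Brownian motion generated by $\Delta$ travels a distance $l$ within time $\tau$. Then $\beta\le Ce^{-l^2/(4\tau)}$. For $x\in\Gamma'$, the Feynman--Kac formula and the Cauchy--Schwarz inequality give
\[
\big|(e^{-\tau H^0}-e^{-\tau H''})\varphi(x)\big|\le e^{\tau l}\beta^{1/2}\big(e^{\tau\Delta}|\varphi|^2(x)\big)^{1/2}.
\]
Integrating over $x$ and taking adjoints, we get $\|(e^{-\tau H^0}-e^{-\tau H''})\one_{\Gamma'}\|\le e^{-l}$.

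Let $P$ be the spectral projection of $H''$ onto $(-\infty,l/\tau]$. Then $\|e^{-\tau H''}(1-P)\|\le e^{-l}$. With $t=\tau/l=l^{-d-5}$, we have
\[
\rank P\le e\,\Tr e^{-tH''}\le e^{1+tl}\,l^{d+1}(4\pi t)^{-d/2}\le l^b .
\]
The operator $F=e^{\tau E}G^0e^{-\tau H''}P\one_{\Gamma'}$ therefore has rank at most $l^b$. It satisfies
\[
\|G^0\one_{\Gamma'}-F\|\le2\tau+4e^{2\sqrt l-l}\le l^{-d-3}.\qquad\qed
\]

\section{Proof of Lemma \ref{standard}}\label{appC}

(i) Let $c=\dist(I',\sigma(H_0))$ and $E\in I'$. Let $P$ be the spectral projection of $H_X$ onto $[E-c/2,E+c/2]$. For $\psi\in\Ran P$ we have
\[
\psi=(H_0-E)^{-1}(H_X-E)\psi-(H_0-E)^{-1}V_X\psi .
\]
Hence $\|(H_0-E)^{-1}V_X\psi\|\ge\frac12\|\psi\|$. So $\rank P$ is at most the number of singular values of $(H_0-E)^{-1}V_X$ that are at least $\frac12$.

The operator $(H_0-E)^{-1}(1-\Delta)$ has a bounded extension. By \cite[Theorem 4.1]{Sim05}, the Schatten norm of order $d$ of $(1-\Delta)^{-1}V_X$ is at most $C\|V_X\|_{L^d}\le C\,\#X$. Thus $\rank P\le C(\#X)^d$. Finitely many such intervals cover a neighbourhood of $I'$.

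(ii) Let $v_x$ be the supremum of $|U+V_\Pi|$ on $x+[-1,2]^d$. All moments of $v_x$ are bounded uniformly in $x$. The operator $H$ maps $\Ran\one_{I'}(H)$ boundedly into itself, and every $\varphi$ in this space satisfies
\[
-\Delta\varphi=H\varphi-(U+V_\Pi)\varphi .
\]
Apply interior $L^q$ estimates and the Sobolev inequality finitely many times, on shrinking cubes, to $\varphi,H\varphi,H^2\varphi,\dots$. This gives
\[
\|\chi_x\varphi\|_\infty\le C(1+v_x)^C\|\varphi\| .
\]
So $\chi_x\one_{I'}(H)$ maps $L^2$ into $L^\infty$ of a unit cube with this norm. Therefore
\[
\|\chi_x\one_{I'}(H)\|_{\rm HS}\le C(1+v_x)^C .
\]
Square this bound, multiply by $\langle x\rangle^{-2d}$, sum over $x\in\Z^d$ and take expectations. \qed

\end{document}
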